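# The optimal fraction of Δ in colouring graphs without large cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonamy, Kelly, Nelson and Postle proved that a graph of maximum degree Δ and clique number ω has chromatic number $O(\Delta\sqrt{\log\omega/\log\Delta})$. We improve this to $O(\Delta\log(\omega\log\Delta)/\log\Delta)$, which is optimal up to a constant factor for $(\log\Delta)^{1+\varepsilon}\le\omega\le\Delta$. We prove a nearly matching bound for list colouring. For the independence number we also determine the sharp constant when ω is a power $d^x$ of the average degree and $1/x$ is not an integer.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. Throughout, $\Delta\ge3$ and $\omega\ge2$ are upper bounds on the maximum degree and the clique number.

### Previous results

Bonamy, Kelly, Nelson and Postle [1] proved that, for large Δ,
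$$\chi(G)\le\chi_\ell(G)\le 72\,\Delta\sqrt{\log\omega/\log\Delta}.$$
Molloy [9], strengthening a theorem of Johansson, proved $\chi_\ell(G)\le200\,\omega\Delta\log\log\Delta/\log\Delta$. Davies, Kang, Pirot and Sereni [4] improved the constants in both bounds, replacing 72 by $5+o(1)$.

For fixed ω, OpenAI [12, 13] recently proved $\chi_\ell(G)=O_\omega(\Delta/\log\Delta)$, and $\alpha(G)=\Omega_\omega(n\log d/d)$ for $n$-vertex graphs of average degree $d$. Kang obtained $\alpha(G)=\Omega(n\log d/(\omega d))$; see [3]. Davies, Dhawan, Methuku, Nguyen and Seo [3] extended this to fractional colouring.

To my knowledge, for $\log\Delta\le\omega\le\Delta^{o(1)}$ the square-root bound of [1] has remained the best known order, even for the independence number.

### New results

Put
$$g(\Delta)=\frac{\log\Delta}{\log(\omega\log\Delta)}.$$

**Theorem 1.** There is an absolute constant $C$ such that every graph with maximum degree at most Δ and clique number at most ω satisfies
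$$\chi(G)\le \frac{C\Delta}{g(\Delta)}=C\Delta\,\frac{\log\omega+\log\log\Delta}{\log\Delta}.$$

**Theorem 2.** Under the same hypotheses, $\chi_\ell(G)\le C\Delta\,\dfrac{\log(2+g(\Delta))}{g(\Delta)}$.

**Theorem 3.** For every $\varepsilon>0$ there is $d_0$ such that the following holds for $d\ge d_0$. Let $G$ have $n$ vertices, average degree at most $d$ and clique number at most ω. If $s\ge1$ is an integer with $(\omega\log^6d)^{s-1}\le d^{1-\varepsilon}$, then
$$\alpha(G)\ge(1-\varepsilon)\,\frac{sn}{d}.$$

Suppose $\omega=\Delta^{o(1)}$. Then Theorem 1 improves the bounds of [1, 4, 9] by an unbounded factor as soon as $\omega\to\infty$, and Theorem 2 does so as soon as $\omega/\log\log\Delta\to\infty$. In the latter range Theorem 1 also beats the fractional bound $O(\omega\Delta/\log\Delta)$ of [3].

The authors of [1] ask for the best function $f$ such that $\omega\le\Delta^{1/f(c)}$ forces $\chi_\ell\le\Delta/c$. For large Δ they show $\Omega(c)\le f(c)\le(72c)^2$. Theorem 2 gives $f(c)=O(c\log c)$. For ordinary colouring, Theorem 1 gives the exact order $\Theta(c)$.

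**Sharpness of Theorem 1.** Let $(\log\Delta)^{1+\varepsilon}\le\omega\le\Delta$. On Δ vertices, make each pair a non-edge independently with probability $p=4\log\Delta/\omega$. A first moment calculation shows that, with high probability, the clique number is at most ω and $\alpha\le\lceil4\log\Delta/\log(1/p)\rceil$. Hence $\chi=\Omega_\varepsilon(\Delta/g(\Delta))$.

**Sharpness of Theorem 3.** Bradač [2] proved that the Ramsey number $r(s+1,t)$ is $t^{s-o(1)}$ for fixed $s\ge2$. So there are graphs on $d$ vertices with $\alpha\le s$ and clique number at most $d^{1/s+o(1)}$. Fix $x\in(0,1)$ with $1/x\notin\mathbb Z$. It follows that the infimum of $\alpha(G)d/n$, over graphs of average degree at most $d$ and clique number at most $d^x$, tends to exactly $\lceil1/x\rceil$. For maximum degree, the case $s=2$ of Theorem 3 follows from Fajtlowicz's bound $\alpha\ge 2n/(\Delta+\omega+1)$ [6].

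**Scope.** For bounded ω, the bounds of [12, 13] are stronger than ours. We do not obtain the correspondence-colouring or local-list versions that [1] gives for its bound.

### Method

Section 3 finds, in an arbitrary graph, a large random set of nearly maximal entropy in which the ends of every edge have a common neighbour in a sparse set of "hubs". Section 4 removes these edges at an entropy cost of $O(\log(\omega\log\Delta))$ each. Enough entropy survives to force the set to stay large. Sections 5 and 6 turn this into colourings, and Section 7 proves Theorem 3.

The mean-preserving reweighting in Section 3 comes from Johansson's method (see [10], and also [7]). Weighted edge and triangle counts play a similar role in [12]. The exchange arguments were inspired by Erdős and Szemerédi [5] and by the symmetrisation behind the Motzkin–Straus theorem [11]. Lemma 4 uses Sinkhorn-type matrix scaling.

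## 2. Tools

We write $e(X)$ for the number of edges inside $X$, $w(X)=\sum_{v\in X}w_v$, and $B(v,r)$ for the ball of radius $r$ about $v$.

**Probability.** We use three standard facts [8, 10].

- *Local Lemma.* Suppose each of finitely many events is determined by some of a family of independent variables, has probability at most $p$, and shares variables with at most $r\ge1$ other events. If $4pr\le1$, then with positive probability none occurs.
- *Chernoff bounds.* A sum $X$ of independent indicators with mean $\mu$ satisfies $\mathbb P(X\le\mu/2)\le e^{-\mu/8}$, and $\mathbb P(X\ge2\mu')\le e^{-\mu'/3}$ for $\mu'\ge\mu$.
- *McDiarmid's inequality.* A function of independent variables, which the $i$th variable can change by at most $c_i$, exceeds its mean by $\tau$ with probability at most $\exp(-2\tau^2/\sum c_i^2)$.

**Entropy.** Let $H$ denote Shannon entropy. If $W$ is a positive function on a finite set and $X$ is a random element of that set, then
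$$H(X)+\mathbb E\log W(X)\le\log\sum_xW(x),\tag{1}$$
with equality when the law of $X$ is proportional to $W$. Taking $W(X)=q^{|X|}$ gives the following. If $X$ is a random subset of a finite set $U$, and $U$ is determined by a random variable $Y$, then
$$H(X\mid Y)\le\mathbb E|X|\log(1/q)+q\,\mathbb E|U|\qquad(q>0).\tag{2}$$

**Cliques.** The clique number enters only through the Motzkin–Straus inequality [11]. For nonnegative vertex weights $y$,
$$\Big(\sum_vy_v\Big)^2\le\omega\sum_{(u,v):\,uv\notin E}y_uy_v.\tag{3}$$
The last sum is over ordered pairs and includes $u=v$.

**Lemma 4.** Let μ be a probability measure on the vertices of a graph with clique number at most ω. There is a measure π on $\{(u,v):uv\notin E\}$, diagonal included, with both marginals equal to μ and $H(\pi)\ge2H(\mu)-\log\omega$.

*Proof.* Restrict to the support of μ, and let $Q(y)$ be the last sum in (3). Since $Q(y)\ge\sum y_v^2$, the function $2\sum\mu_v\log y_v-Q(y)$ attains a maximum over positive vectors $y$. At a maximiser, $\mu_u=y_u\sum_{v:uv\notin E}y_v$ for all $u$.

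So $\pi(u,v)=y_uy_v\mathbf 1[uv\notin E]$ has marginals μ, and $Q(y)=1$. By Jensen's inequality and (3),
$$2H(\mu)-H(\pi)=2\sum_v\mu_v\log\frac{y_v}{\mu_v}\le2\log\sum_vy_v\le\log\omega.\qquad\square$$

Let $\pi[\mu]$ denote the coupling of this kind with maximum entropy. It is unique by strict concavity.

**Local rules.** Consider graphs of maximum degree at most $D$, where $D\ge2$. Give each vertex its own sequence of independent uniform random numbers. An *$R$-local rule* computes a state for each vertex $v$ from the isomorphism type of the rooted graph $G[B(v,R)]$ decorated with these numbers. The same rule is used for all graphs, so the law of its output is invariant under automorphisms.

Our rules run in rounds, each using fresh numbers. If the current states come from an $R$-local rule, then their joint *law* on $B(v,r)$ is determined by $G[B(v,R+r)]$. A round may therefore consult both the states and their law within a bounded distance, and it increases the radius by only $O(1)$. To sample from a canonically defined distribution on pairs near $v$, order the nearby vertices by fresh numbers and use one more number at $v$.

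Put $\sigma=D^{-7}$. A *schedule* is the following random set $S$. Using fresh numbers, take each vertex $z$ whose number is smallest in $B(z,6)$, and retain it with probability $\sigma|B(z,6)|\le1$. Every vertex lies in $S$ with probability exactly σ, and distinct members of $S$ are at distance at least 7.

## 3. A high-entropy set whose edges are covered

Let $d$ be large and put
$$L=\log d,\qquad b=(\log L)^{1/4}.$$
All $o(\cdot)$ terms refer to $d\to\infty$ and are uniform in the graph and in $D,k,\omega$.

Given $\Sigma\subseteq V(G)$, let $c(u,v)=|N(u)\cap N(v)\cap\Sigma|$. An edge $uv$ is *covered* if $c(u,v)\ge1$, and *open* otherwise. A set $I$ is *admissible* if every edge of $G[I]$ is covered and every vertex of $I$ has at most $L^4$ neighbours in Σ. Define
$$\Phi(I)=\sum_{x\in\Sigma}|N(x)\cap I|^2=\sum_{u,v\in I}c(u,v).$$

**Lemma 5.** Let $D\ge d$ and $1\le k\le L/b^3$. There is a $D^8$-local rule, depending only on $d,D,k$, with the following property. On any $n$-vertex graph of average degree at most $d$ and maximum degree at most $D$, it produces a set Σ and an admissible set $I$ such that, with $m=kn/d$,
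$$(1-o(1))m\le\mathbb E|I|\le m,\qquad \mathbb E\,e(I)\le(\tfrac12+o(1))km,$$
$$\mathbb E\,\Phi(I)\le L^4m,\qquad H(I\mid\Sigma)\ge(1-o(1))mL.$$

*Proof.* Put $\rho=k/d$, $\kappa=L/b^2$ and $\bar w=\rho e^\kappa$. Then $\bar w=d^{-1+o(1)}$, so $b\bar w\le1/2$.

Start with $I=\Sigma=\emptyset$ and $w_v=\rho$ for all $v$. Write $a_v=w_v+\mathbf 1[v\in I]$. Let $U(z)$ be the set of vertices currently joined to $z$ by an open edge. Perform $\lceil b/\sigma\rceil$ rounds, each with two steps.

- **Cleaning.** Simultaneously set $w_v=0$ for every $v$ with $a(N(v))>L$ or $w_v>\bar w$.
- **Selection.** Draw a schedule $S$. For each $z\in S$, draw independent indicators $\xi_z,\zeta_z$ with means $w_z,bw_z$. Multiply $w_u$ by $(1-\xi_z)/(1-w_z)$ for every $u\in U(z)$. Add $z$ to $I$ if $\xi_z=1$, and to Σ if $\zeta_z=1$. Then set $w_z=0$.

Zero weights stay zero, and nonzero weights lie in $[\rho,2\bar w]$. Cleaning only lowers the $a_v$. Selection preserves the conditional expectation of each $a_v$, even given $S$.

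By induction, if $z\in I$ and $zu$ is open, then $a_u=0$. Indeed, when $z$ joined $I$ we set $w_u=0$, and $u$ was not in $I$ because $w_z$ was positive. In particular, all edges of $G[I]$ are covered.

*Step 1: edges.* Define
$$M=\sum_{uv\in E}a_ua_v,\qquad M^\circ=\sum_{uv\text{ open}}a_ua_v=\sum_{uv\text{ open}}w_uw_v.$$
In a selection step, the term of an edge $uv$ can be affected only by a scheduled vertex $z\in N[u]\cup N[v]$. There is at most one such vertex, and there are three cases.

- If $z\in\{u,v\}$, then $a_ua_v$ keeps its mean when $uv$ is covered, and becomes zero when $uv$ is open.
- If $z\notin\{u,v\}$ is adjacent to just one end, then the mean of $a_ua_v$ and the status of $uv$ are unchanged.
- Let $z$ be a common neighbour. If $zu$ and $zv$ are both open, the mean of $a_ua_v$ rises by $w_uw_vw_z/(1-w_z)\le2w_uw_vw_z$; otherwise it is unchanged. If $uv$ is open, it stays open only when $\zeta_z=0$. Its expected contribution to $M^\circ$ is then at most
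$$w_uw_v\frac{1-bw_z}{1-w_z}\le w_uw_v\big(1-(b-1)w_z\big).$$

Let Θ be the sum, over triangles $uvz$, of $w_uw_vw_z$ times the number of open edges of the triangle. In a triangle, the number of vertices incident with two open edges is at most the number of open edges. So the expected change of $M$ is at most $-2\sigma M^\circ+2\sigma\Theta$, and that of $M^\circ$ is at most $-(b-1)\sigma\Theta$. Hence selection lowers
$$Y=M+\frac2{b-1}M^\circ$$
by at least $2\sigma M^\circ$ in expectation.

Let $\Lambda_1$ be the total weight cleaned because $a(N(v))>L$, and let $\Lambda_2$ be the rest of the cleaned weight. Cleaning never increases $M^\circ$, and it lowers $M$ by at least $L\Lambda_1/2$ in total. At the end, $Y\ge e(I)$. Write $M_t^\circ$ for the value of $M^\circ$ before the $t$th selection, and $Y_0$ for the initial value of $Y$. Then
$$\mathbb E\,e(I)+2\sigma\sum_t\mathbb EM_t^\circ+\frac L2\mathbb E\Lambda_1\le Y_0\le\Big(1+\frac2{b-1}\Big)\frac{km}2.\tag{4}$$

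*Step 2: size.* The quantity $\sum_vw_v\log(w_v/\rho)$ starts at zero and has nonnegative terms. Scheduling $z$ raises the expected term of $u\in U(z)$ by $w_u\log\frac1{1-w_z}\le2w_uw_z$. So a selection raises the sum by at most $4\sigma M^\circ$ in expectation. Cleaning lowers it by at least $\kappa\Lambda_2$ in total. By (4),
$$\mathbb E(\Lambda_1+\Lambda_2)\le 2Y_0/L+2Y_0/\kappa=O(m/b).$$

Each selection multiplies the expected total weight by $1-\sigma$, so the expected final weight is at most $me^{-b}$. The sum $a(V)=|I|+w(V)$ starts at $m$ and keeps its mean under selection. Therefore $(1-o(1))m\le\mathbb E|I|\le m$. Also $\mathbb E|\Sigma|=b\,\mathbb E|I|\le bm$.

*Step 3: the bound on Φ.* Fix a vertex $x$. At most one scheduled vertex $z$ lies in $B(x,2)$, and it changes $a(N(x))$ by
$$(\xi_z-w_z)\Big(\mathbf 1[z\in N(x)]-\frac{w(U(z)\cap N(x))}{1-w_z}\Big).$$
This has mean zero. If $w_z>0$ after cleaning, then $w(U(z))\le L$. So the second moment of the change is at most
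$$w_z\mathbf 1[z\in N(x)]+2Lw_z\,w(U(z)\cap N(x)).$$
Summing over $z$, a selection raises $a(N(x))^2$ in expectation by at most
$$\sum_{u\in N(x)}\sigma w_u\big(1+2L\,w(U(u))\big).\tag{5}$$

Put $\psi(w)=w+2Lw\log(2\bar w/w)$ and $\psi(0)=0$. Scheduling $u$ lowers $\psi(w_u)$ by at least $w_u$. Scheduling $z\in U(u)$ lowers its mean by $2Lw_u\log\frac1{1-w_z}\ge2Lw_uw_z$. Comparing with (5), we see that
$$a(N(x))^2+\sum_{u\in N(x)}\psi(w_u)$$
is a nonnegative supermartingale, since cleaning can only lower it.

If $x$ joins Σ in some round, then $a(N(x))\le2L$ at the end of that round. The supermartingale is then at most $4L^2+2L(1+2L^2)\le5L^3$. Its final value is at least $|N(x)\cap I|^2$. Hence
$$\mathbb E\,\Phi(I)\le5L^3\,\mathbb E|\Sigma|\le5bL^3m.\tag{6}$$

*Step 4: entropy.* A vertex's indicators can be nonzero only the first time it is scheduled. So, given all the schedules, the pair $(I,\Sigma)$ and the sequence of indicators determine each other. An indicator of mean $p$ has entropy at least $p\log(1/p)$. The chain rule therefore gives
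$$H(I,\Sigma)\ge\mathbb E|I|\log\frac1{\bar w}+\mathbb E|\Sigma|\log\frac1{b\bar w}.$$
By (2), $H(\Sigma)\le\mathbb E|\Sigma|\log\frac1{b\rho}+bm$. Subtracting,
$$H(I\mid\Sigma)\ge\mathbb E|I|\log\frac1{\bar w}-\kappa bm-bm=(1-o(1))mL.$$

*Step 5: admissibility.* Delete from $I$ all vertices with more than $L^4$ neighbours in Σ. There are at most $\Phi(I)/L^4$ of them, which is $o(m)$ in expectation by (6). By (2) with $q=1/d$, the deleted set has entropy $o(mL)$. So all four estimates hold for the remaining admissible set. The radius of the rule is $O(bD^7)\le D^8$. $\square$

## 4. Removing the covered edges

**Proposition 6.** For all sufficiently large $D$ and all $\omega\ge2$, there is a $D^{10}$-local rule with the following property. On every $n$-vertex graph with maximum degree at most $D$ and clique number at most ω, it produces an independent set $J$ with
$$\mathbb E|J|\ge \frac{g(D)}{18D}\,n.$$

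*Proof.* If $g(D)<6$, take the vertices whose random number is smallest in their closed neighbourhood. This gives $\mathbb E|J|\ge n/(D+1)$, which suffices.

Otherwise apply Lemma 5 with $d=D$ and $k=g(D)/6$. Note that
$$1\le k\le\frac{L}{6\log L},\qquad k\log(\omega L^6)\le L.$$
Put $p=D^{-2}$. Keeping Σ unchanged, we update $I$ in $T=\lceil L/(p\sigma)\rceil$ rounds of the following form.

1. Draw a schedule $S$. Each $x\in S\cap\Sigma$ independently picks at most one ordered pair $(u_x,v_x)$ of adjacent vertices of $I\cap N(x)$, each pair having probability $p$. Let $A$ be the set of those $x$ that pick a pair. Remove all picked vertices from $I$, leaving $I_0$.
2. For $x\in A$, let its *view* be $V_x=(\Sigma\cap B(x,3),\,I_0\cap B(x,3))$. Let $\mu_x$ be the conditional law of $u_x$ given the event $x\in A$ and the value of $V_x$. By symmetry, this is also the conditional law of $v_x$.
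3. Independently for each $x\in A$, draw $(u'_x,v'_x)$ from $\pi[\mu_x]$. Add these vertices to $I_0$ to obtain the new set $I'$. We allow $u'_x=v'_x$.

The law $\mu_x$ is computed from the view and the law of $(\Sigma,I)$ on $B(x,3)$. So each round adds $O(1)$ to the radius, and the total radius is $D^8+O(LD^9)\le D^{10}$.

By construction we have the following property.

> (∗) Given $x\in A$, the four pairs $(V_x,u_x)$, $(V_x,v_x)$, $(V_x,u'_x)$, $(V_x,v'_x)$ have the same law.

Also, vertices picked or added by different members of $A$ are at distance at least 5. They are therefore nonadjacent and have no common neighbour.

*Admissibility.* The vertex $u_x$ lies in $N(x)\setminus I_0$, has at most $L^4$ neighbours in Σ, and sends only covered edges to $I_0$. These are properties of $(V_x,u_x)$. By (∗), they also hold for $u'_x$ and $v'_x$. Since $u'_xv'_x$ is not an edge, $I'$ is admissible.

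*Edges.* For $u\in N(x)$, the number $|N(u)\cap I_0|$ is a function of $(V_x,u)$. Each picked pair is an edge, and no added pair is. So (∗) gives
$$\mathbb E\,e(I')\le\mathbb E\,e(I)-\mathbb E|A|.\tag{7}$$
Since every edge of $G[I]$ is covered,
$$\mathbb E|A|=2p\sigma\,\mathbb E\sum_{x\in\Sigma}e(I\cap N(x))\ge2p\sigma\,\mathbb E\,e(I).\tag{8}$$
By (7), the sum of $\mathbb E|A|$ over all rounds is at most $(\frac12+o(1))km$.

*The quantity Φ.* For $u\in N(x)$, the number $c(u,u)+2\sum_{y\in I_0}c(u,y)$ is also a function of $(V_x,u)$. Moreover $c(u'_x,v'_x)\le L^4$. So (∗) gives $\mathbb E\Phi(I')\le\mathbb E\Phi(I)+2L^4\mathbb E|A|$. Hence, in every round,
$$\mathbb E\,\Phi(I)\le L^4m+2L^4km\le L^5m.\tag{9}$$

*Entropy.* Put $Z=(\Sigma,S)$ and
$$P=\{(x,u_x,v_x):x\in A\},\qquad P'=\{(x,u'_x,v'_x):x\in A\}.$$
The schedule is independent of $(\Sigma,I)$. Given $(I,Z)$, each value of $P$ has probability at most $p^{|A|}$. Thus
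$$H(I,P\mid Z)\ge H(I\mid\Sigma)+\mathbb E|A|\log(1/p).\tag{10}$$

Subadditivity, together with the fact that conditioning lowers entropy, gives
$$H(P\mid I_0,A,Z)\le\mathbb E\sum_{x\in A}2H(\mu_x).$$
The new pairs are conditionally independent, so Lemma 4 gives
$$H(P'\mid I_0,A,Z)=\mathbb E\sum_{x\in A}H(\pi[\mu_x])\ge\mathbb E\sum_{x\in A}\big(2H(\mu_x)-\log\omega\big).$$
Now $(I,P)$ and $(I_0,A,P)$ determine each other. So do $(I',P')$ and $(I_0,A,P')$, because the added vertices lie outside $I_0$. Therefore
$$H(I',P'\mid Z)\ge H(I,P\mid Z)-\mathbb E|A|\log\omega.\tag{11}$$

Finally, $P'$ is a subset of $\{(x,u,v):x\in S\cap\Sigma,\ u,v\in I'\cap N(x)\}$. For $x\in S$ we have $|I'\cap N(x)|\le|I\cap N(x)|$, so this set has expected size at most $\sigma\,\mathbb E\Phi(I)$. By (9), and (2) with $q=pL^{-6}$,
$$H(P'\mid I',Z)\le\mathbb E|A|\log(L^6/p)+p\sigma m/L.\tag{12}$$
Combining (10), (11) and (12),
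$$H(I'\mid\Sigma)\ge H(I'\mid Z)\ge H(I\mid\Sigma)-\mathbb E|A|\log(\omega L^6)-p\sigma m/L.$$

*Conclusion.* The total entropy loss over all rounds is at most
$$(\tfrac12+o(1))km\log(\omega L^6)+2m\le(\tfrac12+o(1))mL.$$
So the final set satisfies $H(I)\ge(\frac12-o(1))mL$. By (2), $H(I)\le L\,\mathbb E|I|+n/D$. Hence $\mathbb E|I|\ge(\frac12-o(1))m$.

By (7) and (8), the final set also satisfies $\mathbb E\,e(I)\le km(1-2p\sigma)^T=o(m)$. Delete both ends of every remaining edge. This leaves an independent set of expected size at least $m/3=g(D)n/(18D)$. $\square$

## 5. From the average vertex to every vertex

Linear programming duality would equalise the marginals by a global mixture of processes, which destroys locality. We use a branched copy of the graph and a fixed point instead.

**Proposition 7.** Let Δ be large, and let $G$ have maximum degree at most Δ and clique number at most ω. There is a random independent set $J$ with
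$$\mathbb P(v\in J)\ge\frac{g(\Delta)}{432\Delta}\qquad\text{for every vertex }v.$$
Moreover, there are independent random variables attached to the vertices such that the event $v\in J$ is determined by those within distance $(3\Delta)^{10}+1$ of $v$.

*Proof.* Put $V=V(G)$, $n=|V|$ and $\beta=g(\Delta)/(54\Delta)$.

Given levels $\ell:V\to\mathbb Z_{\ge0}$, put $y_v=2^{\ell_v}$ and $V_\ell=\{v:y(N(v))\le2\Delta y_v\}$. Since $\sum_vy(N(v))\le\Delta\,y(V)$, we have $y(V_\ell)\ge y(V)/2$.

Define a graph $G_\ell$ on the pairs $(v,\tau)$ with $v\in V_\ell$ and $\tau\in\{0,1\}^{\ell_v}$. Join $(u,\tau)$ to $(v,\tau')$ if $uv\in E(G)$ and one string is a prefix of the other. The degree of $(v,\tau)$ is at most
$$\sum_{u\in N(v)}\max(1,y_u/y_v)\le3\Delta.$$
The projection to $G$ is a homomorphism, so $G_\ell$ has clique number at most ω.

Run the rule of Proposition 6 on $G_\ell$ with $D=3\Delta$, obtaining $\tilde J$. Let
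$$J_\ell=\{v\in V_\ell:(v,0\cdots0)\in\tilde J\}.$$
This set is independent in $G$, because of any two all-zero strings one is a prefix of the other.

Flipping the $i$th bit of every string of length at least $i$ is an automorphism of $G_\ell$. So all copies of a vertex are equally likely to lie in $\tilde J$. Since $g(3\Delta)\ge g(\Delta)$,
$$\sum_v2^{\ell_v}\,\mathbb P(v\in J_\ell)=\mathbb E|\tilde J|\ge\beta\,y(V_\ell)\ge\frac\beta2\sum_v2^{\ell_v}.\tag{13}$$

Choose an integer $h$ with $2^h>8n/\beta$. For $z\in[0,h]^V$, round each $z_v$ independently up or down to an integer $\ell_v$ of mean $z_v$. Let $f_v(z)=\mathbb P(v\in J_\ell)$, where the probability now includes the rounding. Each $f_v$ is continuous. Since $2^{z_v}\ge2^{\ell_v}/2$ and $\mathbb E2^{\ell_v}\ge2^{z_v}$, inequality (13) gives
$$\sum_v2^{z_v}f_v(z)\ge\frac\beta4\sum_v2^{z_v}.\tag{14}$$

Consider the map that replaces each $z_v$ by $z_v+\beta/8-f_v(z)$, truncated to $[0,h]$. By Brouwer's theorem it has a fixed point $z$. At this point, $z_v>0$ implies $f_v(z)\le\beta/8$, and $z_v<h$ implies $f_v(z)\ge\beta/8$.

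The first implication and (14) give
$$\frac\beta4\sum_v2^{z_v}\le\frac\beta8\sum_v2^{z_v}+n.$$
Thus $2^{z_v}\le8n/\beta<2^h$ for every $v$. By the second implication, $f_v(z)\ge\beta/8$ for every $v$.

Use this fixed, deterministic $z$ and set $J=J_\ell$. Attach to each vertex its rounding and the random numbers of all its possible copies. Membership of a vertex in $V_\ell$ depends only on the levels in its closed neighbourhood, and projection does not increase distances. This gives the stated radius. $\square$

## 6. Proofs of Theorems 1 and 2

**Lemma 8.** Let Δ be large, $g=g(\Delta)$ and $t\ge1$, and suppose that $q=\lceil10^6t\Delta/g\rceil\le\Delta$. Let $G$ have maximum degree at most Δ and clique number at most ω, and give each vertex $v$ a list $\mathcal L(v)$ of $q$ colours. Then there are independent sets $J_c\subseteq\{v:c\in\mathcal L(v)\}$, one for each colour $c$, such that the set $X$ of vertices lying in fewer than two of them satisfies
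$$|N(v)\cap X|\le e^{-t}\Delta\qquad\text{for all }v.$$

*Proof.* We first thin the lists. Put $\eta=\Delta^{-19/20}$ and $D=2\eta\Delta=2\Delta^{1/20}$. Keep each colour of each list independently with probability η. We require, for every vertex $v$, that:

- $v$ keeps between $\eta q/2$ and $2\eta q$ colours;
- each colour is kept by at most $D$ neighbours of $v$.

We have $\eta q\ge\Delta^{1/20}/\log\Delta$, and at most $\Delta^2$ colours occur on $N(v)$. By the Chernoff bounds, the requirement at $v$ fails with probability at most $(\Delta^2+2)e^{-\eta q/8}$. It shares variables with at most $\Delta^2$ other requirements. By the Local Lemma we may fix an outcome satisfying all of them.

Let $G_c$ be the subgraph induced by the vertices that keep $c$. It has maximum degree at most $D$. Apply Proposition 7 to each $G_c$, independently, to obtain $J_c$.

Since $g(D)\ge g/20$, the number of sets $J_c$ containing a given vertex is a sum of independent indicators with mean at least
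$$\frac{\eta q}2\cdot\frac{g}{20\cdot432\,D}=\frac{qg}{34560\Delta}\ge16t.$$
So each vertex lies in $X$ with probability at most $e^{-2t}\le e^{-t}/2$.

Fix $v$ and put $n_c=|N(v)\cap V(G_c)|$. Changing $J_c$ changes $|N(v)\cap X|$ by at most $n_c$. We have $n_c\le D$ and $\sum_cn_c\le2\eta q\Delta\le D\Delta$, so $\sum_c n_c^2\le D^2\Delta$. Also, $q\le\Delta$ implies $t\le10^{-6}\log\Delta$. McDiarmid's inequality gives
$$\mathbb P\big(|N(v)\cap X|>e^{-t}\Delta\big)\le\exp\Big(-\frac{e^{-2t}\Delta}{2D^2}\Big)\le\exp(-\Delta^{4/5}).$$

This event is determined by the variables within distance $(3D)^{10}+2=O(\Delta^{1/2})$ of $v$. It therefore shares variables with at most $\exp(O(\Delta^{1/2}\log\Delta))$ other such events. The Local Lemma completes the proof. $\square$

In both theorems we may assume that Δ is large, since greedy colouring handles bounded Δ once $C$ is large enough. Write $g=g(\Delta)$.

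**Proof of Theorem 1.** Apply Lemma 8 with $t=1$ and identical lists. Using $\lceil10^6\Delta/g(\Delta)\rceil$ colours, we properly colour all vertices outside a set that induces maximum degree at most $\Delta/e$. If this number of colours exceeds Δ, the same conclusion holds by greedy colouring.

Repeat with new colours and the degree bounds $\Delta_i=e^{-i}\Delta$, for as long as $\Delta_i\ge\sqrt\Delta$. In this range $g(\Delta_i)\ge g/2$. Then finish greedily. The number of colours used is at most
$$\sum_{0\le i\le\frac12\log\Delta}\Big(\frac{2\cdot10^6e^{-i}\Delta}g+1\Big)+\sqrt\Delta+1=O(\Delta/g).\qquad\square$$

**Proof of Theorem 2.** Put $t=2\log(2+g)$ and $q=\lceil10^6t\Delta/g\rceil$, and consider lists of size $q$. If $q>\Delta$, colour greedily. Otherwise apply Lemma 8, and put $\delta=e^{-t}\le g^{-2}$.

For each $u\notin X$, fix distinct colours $c_1(u),c_2(u)$ whose sets $J_c$ contain $u$. Colour each vertex of $X$ independently and uniformly from its full list. Consider the following bad events.

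- For adjacent $v,v'\in X$ and a colour $c$ in both lists: both vertices receive $c$.
- For $u\notin X$ and distinct $v,v'\in N(u)\cap X$: $v$ receives $c_1(u)$ and $v'$ receives $c_2(u)$.

Each event involves two vertices of $X$ and has probability at most $q^{-2}$. Each vertex of $X$ is involved in at most $q\delta\Delta+2\delta\Delta^2\le3\delta\Delta^2$ events. Since $4q^{-2}\cdot6\delta\Delta^2\le1$, the Local Lemma gives an outcome with no bad event.

In this outcome $X$ is properly coloured. Each $u\notin X$ has a colour $c_i(u)$ that does not appear on $N(u)\cap X$; assign it to $u$. The sets $J_c$ are independent, so the whole colouring is proper. $\square$

## 7. Proof of Theorem 3

Fix $\varepsilon\in(0,1)$ and put $\gamma=\varepsilon/2$. In this section $o(\cdot)$ terms may depend on ε. Write $\alpha=\alpha(G)$. We may assume $\alpha\le sn/d$.

The hypothesis gives $s\le L/\log L=L/b^4$ for large $d$. So we may apply Lemma 5 with $k=sb$ and $D=\max(d,n)$. Then $\alpha\le m/b=o(m)$.

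*Step 1: bounding the degrees.* Repeatedly delete a vertex of maximum degree from $G[I]$ until nothing remains. For real $K\ge0$, let $I_K$ be the set of vertices that had degree at most $K$ when deleted. The degrees at deletion are nonincreasing and sum to $e(I)$. So $G[I_K]$ has maximum degree at most $K$, and
$$e(I)=\int_0^\infty|I\setminus I_K|\,dK.$$

We claim that some $K\in[\gamma k,k]$ satisfies $\mathbb E|I_K|\ge(1-\gamma)Km/k$. Otherwise $\mathbb E|I_K|\le(1-\gamma)\max(K,\gamma k)\,m/k$ for all $K\le k$. Integrating over $[0,k]$ would give
$$\mathbb E\,e(I)\ge\Big(1-o(1)-\frac{(1-\gamma)(1+\gamma^2)}2\Big)km.$$
This contradicts Lemma 5, because $(1-\gamma)(1+\gamma^2)<1$.

Fix such a $K$, and put $F_0=I_K$ and $m_0=\mathbb E|F_0|$. Then
$$m_0\ge(1-\gamma)Kn/d\ge\gamma m/2.\tag{15}$$
By (2), $H(I\setminus F_0)\le(m-m_0)L+n/d$. Hence
$$H(F_0\mid\Sigma)\ge(1-o(1))m_0L.\tag{16}$$

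*Step 2: a Gibbs measure.* Given Σ, call a pair $(J,F)$ of disjoint vertex sets *allowed* if $J\cup F$ is admissible and every vertex of $J\cup F$ has at most $K$ neighbours in $F$. Give an allowed pair the weight
$$W(J,F)=\lambda^{|F|}\,\theta^{e(J)}\exp\big(-\Phi(J\cup F)/L^4\big),\qquad\lambda=d^{-1+\gamma},\quad\theta=\frac1{\omega L^6}.$$
Given Σ, sample $(J,F)$ with probability proportional to $W$.

The pair $(\emptyset,F_0)$ is allowed. By (1), (16) and the bound $\mathbb E\Phi(F_0)\le L^4m$,
$$H(J,F\mid\Sigma)+\mathbb E\log W(J,F)\ge H(F_0\mid\Sigma)+\mathbb E\log W(\emptyset,F_0)\ge(\gamma-o(1))m_0L.$$
By (2), $H(J,F\mid\Sigma)\le L\,\mathbb E(|J|+|F|)+2n/d$. Substituting and dividing by $L$,
$$\mathbb E|J|+\gamma\,\mathbb E|F|\ge(\gamma-o(1))m_0+L^{-5}\,\mathbb E\,\Phi(J\cup F).\tag{17}$$

*Step 3: $J$ is nearly independent.* Condition on Σ and fix $x\in\Sigma$. For $u\in N(x)$, put $y_u=W(J+u,F)/W(J,F)$ if $u\notin J\cup F$ and $(J+u,F)$ is allowed. Otherwise put $y_u=0$. Then $0\le y_u\le1$ and $\mathbb P(u\in J)=\mathbb Ey_u$.

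Two distinct vertices $u,v\in N(x)$ can be added to $J$ together exactly when each can be added separately, because $x$ covers any edge between them. Hence
$$\mathbb P(u,v\in J)=\theta^{\mathbf 1[uv\in E]}\,e^{-2c(u,v)/L^4}\,\mathbb E[y_uy_v].$$
The exponential factor lies in $[e^{-2},1]$ whenever the expectation is nonzero. Using (3) and $y_u^2\le y_u$, we obtain
$$2\,\mathbb E\,e(J\cap N(x))\le\theta\,\mathbb E\Big(\sum_uy_u\Big)^2\le\theta\omega\,\mathbb E\sum_{(u,v):\,uv\notin E}y_uy_v\le e^2\theta\omega\,\mathbb E|J\cap N(x)|^2.$$

Sum over $x\in\Sigma$ and average over Σ. Every edge of $G[J]$ is covered, so with (17) this gives
$$\mathbb E\,e(J)\le4L^{-6}\,\mathbb E\,\Phi(J)\le\frac4L\big(\mathbb E|J|+\mathbb E|F|\big).$$
Now $|J|\le\alpha+e(J)$ and $|F|\le(K+1)\alpha$, and $K\le k=o(L)$. It follows that
$$\mathbb E|J|\le(1+o(1))\alpha.\tag{18}$$
In particular $\mathbb E|J|=o(m_0)$. So (17) gives $\mathbb E|F|\ge(1-o(1))m_0$.

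*Step 4: most vertices of $F$ have $s$ neighbours in $J$.* Suppose $v\in F$ has at most $s-1$ neighbours in $J$. The pair $(J+v,F-v)$ is allowed, and
$$\frac{W(J+v,F-v)}{W(J,F)}\ge\frac{\theta^{s-1}}\lambda\ge d^{\varepsilon-\gamma}\ge1.$$
The map $(J,F,v)\mapsto(J+v,F-v,v)$ is injective. So the expected number of such vertices $v$ is at most $\mathbb E|J|=o(m_0)$.

The expected number of edges between $J$ and $F$ is therefore at least $(1-o(1))sm_0$. It is also at most $K\,\mathbb E|J|$, since the pair is allowed. By (18) and (15),
$$\alpha\ge(1-o(1))\frac{sm_0}K\ge(1-\gamma-o(1))\frac{sn}d\ge(1-\varepsilon)\frac{sn}d$$
for large $d$. $\square$
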